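\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Fp}{\mathbb{F}_p}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\K}{\mathrm{K}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Sym}{Sym}
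\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\title{A motivic $K(\pi,1)$ theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that finite \'etale covers of a smooth affine variety over a perfect field of characteristic $p$ kill all higher cohomology with coefficients in a torsion homotopy module. Hence the Chow groups of the universal cover are $\Q$-vector spaces in positive codimension. This extends Achinger's $K(\pi,1)$ theorem from \'etale cohomology to algebraic cycles. The geometric input is an unramified Skolem theorem over affine bases of any dimension, for smooth morphisms which need not be proper. As an application, we solve the splitting and cancellation problems for projective modules over $\Fp$-algebras up to finite \'etale covers.
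\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A connected affine $\Fp$-scheme $X$ with a geometric point has a \textbf{universal cover}
\[ \tX \coloneqq \lim X', \]
where $X'$ runs through the pointed connected finite \'etale covers of $X$. Achinger proved that $X$ is a $K(\pi,1)$, so that $\tX$ has no higher \'etale cohomology with finite constant coefficients \cite[Thm.~1.1.1]{Ach}. This leaves open what happens to algebraic cycles on $\tX$, since cycle class maps with finite coefficients are in general not injective. We answer this question for all cohomology theories computed by a Gersten-type complex, that is, for all \textbf{homotopy modules} (\S\ref{subsec:RS}). These include Rost's cycle modules.

\begin{introthm}[Theorem~\ref{Thm:vanishing}, Corollary~\ref{Cor:cycles}]
\label{Thm:A}
Let $X$ be a connected smooth affine scheme over a perfect field of characteristic $p$, and let $M_*$ be a torsion homotopy module. Then $H^i(\tX,M_*)=0$ for all $i>0$. In particular:
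\begin{enumerate}
\item $\CH^i(\tX)$ is a $\Q$-vector space for all $i>0$.
\item For $m$ prime to $p$, the motivic cohomology group $H^i(\tX,\Z/m(j))$ vanishes for all $i\neq 0$ and all $j\geq 0$.
\end{enumerate}
\end{introthm}

Thus every torsion cycle class, including $p$-torsion, dies on a finite \'etale cover, and every cycle class of positive codimension becomes divisible by any given integer on such a cover. Moreover, on $\tX$ the Beilinson--Lichtenbaum comparison with \'etale cohomology is an isomorphism in all bidegrees.

The covers are produced by the following geometric result. A \textbf{quasi-section} of $W\to X$ is an $X$-morphism $Y\to W$ with $Y\to X$ surjective. It is called finite, syntomic or \'etale if $Y\to X$ is so.

\begin{introthm}[Theorem~\ref{Thm:skolem}]
\label{Thm:B}
Let $X$ be an affine $\Fp$-scheme and let $W\to X$ be smooth and quasi-projective. If $W\to X$ has a finite syntomic quasi-section, then it has a finite \'etale quasi-section.
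\end{introthm}

Finding finite quasi-sections is known as a Skolem problem \cite{MB}, and finding finite \'etale ones is the \emph{unramified Skolem problem}. Tamagawa solved the latter over affine curves over finite fields \cite{Tam}. Theorem~\ref{Thm:B} places no restriction on the dimension or the singularities of the base. It is essential for us that $W$ need not be proper, because we apply the theorem to \'etale neighbourhoods. In this way it also strengthens the $K(\pi,1)$ theorem for \'etale cohomology, which only concerns locally constant sheaves.

\begin{introthm}[Theorem~\ref{Thm:cd}]
\label{Thm:C}
Let $X$ be a connected affine $\Fp$-scheme. Then $H^i_{\et}(\tX,\FFF)=0$ for every torsion sheaf $\FFF$ on $\tX$ and all $i\geq 2$.
\end{introthm}

Combining the method of Theorem~\ref{Thm:A} with the rational computation of motivic spheres by Asok--Fasel--Hopkins \cite{AFH}, we find that for smooth $X$ the vector bundles on $\tX$ are classified by their rank and Chern classes (Theorem~\ref{Thm:bundles}). This has the following consequence.

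\begin{introthm}[Corollary~\ref{Cor:modules}]
\label{Thm:D}
Let $R$ be an $\Fp$-algebra and let $P,Q$ be projective $R$-modules of rank $r$.
\begin{enumerate}
\item $P$ and $Q$ become isomorphic on a finite \'etale cover if and only if $[P]-[Q]$ is torsion in $\K_0(R)$.
\item For $0\leq s\leq r$, the module $P$ acquires a free summand of rank $s$ on a finite \'etale cover if and only if $\gamma^i([P]-r)$ is torsion in $\K_0(R)$ for all $i>r-s$.
\end{enumerate}
\end{introthm}

Without passing to covers, splitting theorems such as \cite{Mur,AF,ABH} require the rank to be close to the dimension, and cancellation fails already in corank two \cite{MK}. Theorem~\ref{Thm:D} has no condition on the corank. Positive characteristic is indispensable in Theorem~\ref{Thm:A}: for $n\geq 1$ the smooth affine quadric of dimension $2n$ over $\mathbb{C}$ is simply connected and has $\CH^n\cong\Z$.

Some low-codimension cases of Theorem~\ref{Thm:A} follow directly from Achinger's theorem, for example the prime-to-$p$ part of (1) for divisors. If ramified covers are allowed, then roots of line bundles were extracted by Bloch--Gieseker \cite{BG}, and the cohomology of finite flat group schemes was killed by Bhatt \cite{Bha}. Our proofs borrow three older ideas. Adding $p$-th powers to obtain finiteness without losing \'etaleness goes back to Abhyankar and Katz, and is used in \cite{Tam,Ked,Ach}. Changing a conormal bundle by thickening comes from the theory of set-theoretic complete intersections \cite{Fer}. Finally, Section~\ref{Sec:cycles} globalizes Quillen's proof of the Gersten conjecture \cite[\S 7]{Qui}, in the form given to it by Rost \cite[\S 6]{Ros}.

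\subsection*{Future work}
We do not know whether ``syntomic'' can be weakened to ``flat'' in Theorem~\ref{Thm:B}. Unlike Tamagawa, we do not prescribe the local behaviour of the covers, and we give no bound on their degrees. For torsion strictly $\A^1$-invariant sheaves which do not come from homotopy modules, we prove the vanishing in Theorem~\ref{Thm:A} only for $i\geq 3$.

\subsection*{Leitfaden}
Section~\ref{Sec:skolem} contains the construction of \'etale quasi-sections (Theorem~\ref{Thm:skolem}) and uses no cohomology theory beyond coherent sheaves and $\K_0$.

In Section~\ref{Sec:finite} we deduce that for functors which are invariant under henselian surjections, \'etale covers are as good as syntomic ones (Proposition~\ref{Prop:transfer}). This gives Theorem~\ref{Thm:C}, and it lets us take roots of line bundles on finite $X$-schemes by covering only $X$ (Corollary~\ref{Cor:Pic}).

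In Section~\ref{Sec:cycles} these roots replace the passage to local rings in Quillen's argument, which yields Theorem~\ref{Thm:A}. Section~\ref{Sec:bundles} treats vector bundles by obstruction theory.

\section*{Conventions}
\subsection*{Assumptions}
We fix a prime $p$ and a perfect field $k$ of characteristic $p$. Rings are commutative, and projective modules are finitely generated. Smooth $k$-schemes are separated and of finite type.

\subsection*{Notation}
\begin{enumerate}
\item An \emph{\'etale cover} is a finite \'etale surjection, and a \emph{syntomic cover} is a finite syntomic surjection.\footnote{So all covers in this article are finite. Syntomic means flat and a local complete intersection. We often use that a subscheme of a smooth $X$-scheme of relative dimension $n$ is syntomic over $X$ if it is locally cut out by $n$ equations and has finite fibres.} We use the same terms for rings.
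\item For a presheaf $F$ and a connected scheme $X$, we put $F(\tX)\coloneqq\colim F(X')$. Thus $F(\tX)=0$ if every element of every $F(X')$ dies on an \'etale cover of $X'$.
\item Cohomology without a subscript is Nisnevich cohomology, or coherent cohomology in Section~\ref{Sec:skolem}.
\item The absolute Frobenius is written $\phi$.
\end{enumerate}

\section{\'Etale quasi-sections}
\label{Sec:skolem}

We first arrange that a given quasi-section is cut out by $n$ equations in a scheme which is \'etale over $\A^n_X$. We then perturb these equations.

\begin{Lem}
\label{Lem:tubular}
Let $W\to X$ be a smooth morphism of affine schemes. Then there is an affine scheme $U$ which is \'etale over some $\A^n_X$, together with a smooth $X$-morphism $U\to W$ that has a section.
\end{Lem}

\begin{proof}
Embed $W$ in $\A^n_X$ with normal bundle $N$, and choose a splitting $\sigma\colon N\to\oO_W^n$ of the normal sequence. The map $(w,v)\mapsto w+\sigma(v)$ from the total space of $N$ to $\A^n_X$ is an isomorphism on relative tangent spaces along the zero section. Hence it is \'etale on a principal open neighbourhood $U$ of the zero section.
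\end{proof}

\subsection{Trivializing the cotangent complex}
For a syntomic cover $Y\to X$ of affine schemes, let $\lambda(Y/X)\in\K_0(Y)$ be the class of the cotangent complex. It has rank zero and is additive in towers. If $Y$ is closed with ideal $I$ in a smooth $X$-scheme $U$, then $\lambda(Y/X)=[\Omega_{U/X}|_Y]-[I/I^2]$.

\begin{Def}
For a Noetherian affine $\Fp$-scheme $Y$, let $G(Y)\subset\K_0(Y)$ be the set of classes $[E]-[E']$, where $E,E'$ are vector bundles of the same rank for which there is a linear map $E'\to\Sym^{\geq 1}E$ whose image generates an ideal containing $\Sym^{\geq a}E$ for some $a$.
\end{Def}

In this situation $Y'\coloneqq\Spec(\Sym E/(E'))$ is a syntomic cover of $Y$, and $\lambda(Y'/Y)$ is the pullback of $[E]-[E']$. Taking direct sums shows that $G(Y)$ is a submonoid of $\K_0(Y)$.

\begin{Lem}
\label{Lem:G}
The monoid $G(Y)$ contains every integral combination of line bundles which has rank zero.
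\end{Lem}

\begin{proof}
The $p$-th power map $\phi^*E\to\Sym^pE$ shows that $[E]-[\phi^*E]\in G(Y)$. Every element of $\K_0(Y)$ has the form $[E]-r$ with $r\in\Z$, so $G(Y)$ contains the subgroup $(1-\phi^*)\K_0(Y)$. For a line bundle $L$ and $a\geq 1$ we also have $[L]-[L^a]\in G(Y)$.

The element $x\coloneqq[L]-1$ is nilpotent, say $x^{n+1}=0$. Put $J\coloneqq\Z x+\dots+\Z x^n$. Since $\phi^*x=(1+x)^p-1$, the operator $\phi^*$ acts on $J^i/J^{i+1}$ as $p^i$. For $e\coloneqq\prod_{i=1}^n(p^i-1)$ it follows that
\[ eJ\subset(1-\phi^*)J\subset G(Y). \]
For $a\coloneqq e\cdot n!$ we have $[L^a]-1=\sum_{i=1}^n\binom{a}{i}x^i\in eJ$. Therefore both $x=([L]-[L^a])+([L^a]-1)$ and $-x=(e-1)x+(-ex)$ lie in $G(Y)$.
\end{proof}

\begin{Lem}
\label{Lem:framing}
Let $Y\to X$ be a syntomic cover of Noetherian affine $\Fp$-schemes. Then there is a syntomic cover $Y'\to Y$ with $\lambda(Y'/X)=0$.\footnote{In the language of \cite{EHKSY}, the cover $Y'\to X$ admits a tangential framing.}
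\end{Lem}

\begin{proof}
Write $\lambda(Y/X)=[E]-r$. Let $F\to Y$ be the full flag bundle of $E$, of relative dimension $n$, and let $\oO(1)$ be very ample on $F$. By Gabber--Liu--Lorenzini \cite[Thm.~5.1]{GLL}, for every closed subscheme $Z\subset F$ some positive power of $\oO(1)$ has a section which vanishes identically on no positive-dimensional irreducible component of a fibre of $Z\to Y$. Applying this $n$ times, we find sections of $\oO(d_1),\dots,\oO(d_n)$ whose common zero scheme $Y_1$ has finite fibres over $Y$. The fibres are nonempty by ampleness, so $Y_1\to Y$ is a syntomic cover. In $\K_0(Y_1)$ we have
\[ \lambda(Y_1/X)=[E]-r+[\Omega_{F/Y}]-\textstyle\sum_i[\oO(-d_i)]. \]
Both $E$ and $\Omega_{F/Y}$ are filtered by line bundles on $F$. Hence $-\lambda(Y_1/X)\in G(Y_1)$ by Lemma~\ref{Lem:G}, and we let $Y'\to Y_1$ be the corresponding cover.
\end{proof}

\subsection{Perturbing the equations}
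The next lemma is a relative form of a theorem of Zariski and Fujita on finite base loci. The use of the Koszul complex follows Ein \cite{Ein}.

\begin{Lem}
\label{Lem:koszul}
Let $V$ be a projective scheme over a Noetherian ring $R$, and let $L,\GGG$ be line bundles on $V$. Suppose that the zero scheme $Y$ of $s_1,\dots,s_n\in H^0(V,L)$ is finite over $R$, and that the Koszul complex of the $s_i$ resolves $\oO_Y$. Then
\[ H^0(V,\GGG\otimes L^m)\to H^0(Y,\GGG\otimes L^m) \]
is surjective for $m\gg 0$.
\end{Lem}

\begin{proof}
Consider $N^b\coloneqq\bigoplus_{m\geq 0}H^b(V,\GGG\otimes L^m)$ as a graded module over the polynomial ring $R[s_1,\dots,s_n]$. Its graded pieces are finite over $R$. For $m\geq n$ the Koszul resolution gives a spectral sequence
\[ E_2^{-a,b}=\Tor_a^{R[s]}(N^b,R)_m\ \Longrightarrow\ H^{b-a}(Y,\GGG\otimes L^m). \]
If $N^b$ is finitely generated, then the $b$-th row vanishes for $m\gg 0$.

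We show by descending induction that $N^b$ is finitely generated for $b\geq 1$. It is zero for large $b$. Suppose the claim holds for all $b'>b$. For $m\gg 0$ no nonzero differential enters or leaves $E_2^{0,b}$. As $Y$ is affine, this term must vanish. So $N^b/(s)N^b$ is concentrated in finitely many degrees, and $N^b$ is finitely generated by the graded Nakayama lemma.

Hence for $m\gg 0$ only the row $b=0$ remains, and the edge map $E_2^{0,0}\to H^0(Y,\GGG\otimes L^m)$ is an isomorphism.
\end{proof}

\begin{Thm}
\label{Thm:skolem}
Let $X$ be an affine $\Fp$-scheme and let $W\to X$ be smooth and quasi-projective. If some syntomic cover $Y$ of $X$ admits an $X$-morphism to $W$, then so does some \'etale cover of $X$.
\end{Thm}

\begin{proof}
\emph{Step 1: Equations for $Y$.}
By Noetherian approximation we may assume that $X$ is Noetherian, and by Lemma~\ref{Lem:framing} that $\lambda(Y/X)=0$. By Jouanolou's device \cite{Jou} there is a torsor under a vector bundle on $W$ with affine total space. The map $Y\to W$ lifts to it because $Y$ is affine. So we may assume that $W$ is affine.

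Take $U\to W$ and an \'etale map $g=(g_1,\dots,g_n)\colon U\to\A^n_X$ as in Lemma~\ref{Lem:tubular}, and lift $Y$ to $U$ using the section. We are free to replace $(U,g)$ by $(U\times\A^a,g\times\mathrm{id})$. Doing so once, we make $Y\to U$ a closed immersion with $n\geq 1$. It is regular of codimension $n$, and its conormal bundle is stably free because $\Omega_{U/X}$ is free and $\lambda(Y/X)=0$. Doing so again, we make the conormal bundle free. After shrinking $U$ to a principal open neighbourhood of $Y$, the ideal of $Y$ is generated by a Koszul-regular sequence $f_1,\dots,f_n$. It suffices to find a finite \'etale quasi-section of $U\to X$.

\emph{Step 2: A compactification.}
Choose a closed immersion $U\subset\A^N_X$ whose first $n$ coordinates are the $f_i$, and let $V_0\subset\P^N_X$ be the schematic closure. The corresponding $n$ sections of $\oO(1)$ cut out a subscheme of $V_0$ in which $Y$ is open. Being finite over $X$, it is also closed. So this subscheme is $Y\sqcup Y_\infty$ with $Y_\infty\cap U=\varnothing$.

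Let $V\to V_0$ be the blow-up of $Y_\infty$, with exceptional divisor $E$. Let $D\subset V$ be the preimage of the hyperplane at infinity. It is an effective Cartier divisor with complement $U$. The line bundle $L\coloneqq\oO(1)\otimes\oO(-E)$ is trivialized over $U$, and the $f_i$ extend to sections $s_i\in H^0(V,L)$ whose zero scheme is exactly $Y$. Their Koszul complex resolves $\oO_Y$, as one sees on $U$ and on $V\setminus Y$ separately.

\emph{Step 3: The perturbation.}
Choose $c\geq 1$ such that $g_i\in H^0(V,\oO((c-1)D))$ for all $i$. By Lemma~\ref{Lem:koszul} there are $m\geq 1$ and $\delta\in H^0(V,L^m(-cD))$ with $\delta|_Y=1$. Then $\delta^pg_i$ is a section of $L^{pm}$ which vanishes on $D\cup\{\delta=0\}$. Let $X'\subset V$ be the zero scheme of
\[ s_1^{pm}+\delta^pg_1,\ \dots,\ s_n^{pm}+\delta^pg_n\ \in H^0(V,L^{pm}). \]
It is proper over $X$. A point of $X'$ on $D\cup\{\delta=0\}$ would be a common zero of the $s_i$, hence a point of $Y$, which is impossible. So $X'$ lies in $U\cap\{\delta\neq 0\}$, where it is defined by the equations
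\[ g_i+(f_i^m/\delta)^p=0. \]
Their differentials are $dg_1,\dots,dg_n$, which form a basis of $\Omega_{U/X}$. Thus $X'\to X$ is \'etale and proper, hence finite \'etale.

It remains to see that $X'\to X$ is surjective. Let $x\in X$ and let $Z$ be an irreducible component of the fibre $V_x$ which meets $Y$. It is a projective variety of dimension $n$ on which the $s_i$ have a finite nonempty zero scheme. Hence the intersection number $(L^n\cdot Z)$ is positive. So any $n$ sections of $L^{pm}$ have a common zero on $Z$, and $X'_x\neq\varnothing$.
\end{proof}

\section{Finite schemes over the universal cover}
\label{Sec:finite}

In this section we compute over a ring on which sufficiently many covers split, and then return to \'etale covers by means of Theorem~\ref{Thm:skolem}.

\subsection{Closed algebras}

\begin{Def}
An $\Fp$-algebra $S$ is \emph{closed} if every monic polynomial over $S$ is a product of linear factors and every \'etale cover of $\Spec S$ has a section.
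\end{Def}

The proof of the following lemma uses the classical relation between \'etale covers and Frobenius-linear maps, cf.\ \cite{LS}.

\begin{Lem}
\label{Lem:quotient}
Every quotient $\overline S$ of a closed algebra $S$ is closed.
\end{Lem}

\begin{proof}
Monic polynomials lift to $S$, so they split over $\overline S$. Let $B$ be an \'etale cover of $\overline S$. The $p$-th power map of $B$ induces an isomorphism $\phi^*B\to B$ of projective $\overline S$-modules. Choose $B'$ such that $B\oplus B'$ is free. Then $\phi^*B'$ and $B'$ are stably isomorphic, and after adding a free module to $B'$ they are isomorphic. Thus the $p$-th power map of $B$ is a direct summand of the map $v\mapsto av^{(p)}$ on $\overline S{}^N$, for some $a\in\GL_N(\overline S)$. Here the superscript means that all entries are raised to the $p$-th power.

Replace $a$ by $\mathrm{diag}(a,a^{-1})$. This is a product of elementary matrices, so it lifts to an invertible matrix over $S$. By Lang's theorem, the map $h\mapsto h(h^{(p)})^{-1}$ is an \'etale cover of the general linear group. Since $S$ is closed, we find an invertible matrix $h$ with $ah^{(p)}=h$. Its columns are a basis of fixed vectors. Projecting them to $B$ shows that $B$ is spanned over $\overline S$ by finitely many elements $b$ with $b^p=b$.

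These elements generate a finite product of copies of $\Fp$. Hence $B=\prod_j\overline Se_j$ for orthogonal idempotents $e_j$. Each $\Spec(\overline Se_j)\to\Spec\overline S$ is an \'etale closed immersion, so it is open and closed. These immersions are jointly surjective, which gives a section of $\Spec B\to\Spec\overline S$.
\end{proof}

\begin{Lem}
\label{Lem:closed}
Let $S$ be closed.
\begin{enumerate}
\item $H^i_{\et}(S,\Z/m)=0$ for all $i,m\geq 1$, and $\Pic(S)$ is uniquely divisible.
\item $\Pic(B)$ is divisible for every finite $S$-algebra $B$.
\item $H^i_{\et}(S,\FFF)=0$ for every torsion sheaf $\FFF$ and all $i\geq 2$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) A class in $H^i_{\et}(S,\Z/m)$ is defined over a finitely generated subring. By Achinger's theorem it dies on an \'etale cover, and this cover has a section over $S$. For a prime $\ell\neq p$ we have $\mu_\ell\cong\Z/\ell$ over $S$, so $\ell$ is invertible on $\Pic(S)$ by the Kummer sequence. The ring $S_\red$ is perfect, and $\phi^*$ acts on $\Pic(S_\red)=\Pic(S)$ as multiplication by $p$. So $p$ is invertible as well.

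(2) We may assume that $B$ is reduced. Each of its finitely many generators is a root of a product of monic linear polynomials over $S$. Hence $T\coloneqq\Spec B$ is a finite union of reduced closed subschemes, each of which maps to $\Spec S$ by a closed immersion. We use induction on their number. The case of one piece follows from (1) and Lemma~\ref{Lem:quotient}. In general, let $T_2$ be one piece, $T_1$ the reduced union of the others, and $T_{12}$ their schematic intersection. Milnor patching gives an exact sequence
\[ \oO(T_{12})^\times\to\Pic(T)\to\Pic(T_1)\oplus\Pic(T_2)\to\Pic(T_{12}). \]
The ring $\oO(T_{12})$ is a quotient of $S$, hence closed. So the first group is divisible and the last one is torsion-free. The third group is divisible by induction. The kernel of a map from a divisible group to a torsion-free group is divisible. Therefore $\Pic(T)$ is an extension of divisible groups.

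(3) We may assume that $\FFF$ is constructible. Since monic polynomials split, the local rings of $S$ and of its quotients are strictly henselian \cite[Tag 0DCK]{Stacks}. So $\FFF$ is constant on the strata of a suitable finite stratification. By d\'evissage we may assume that $\FFF$ is the extension by zero of $\Z/m$ from $Z\setminus Z'$, for closed subsets $Z'\subset Z\subset\Spec S$. In the exact sequence
\[ H^{i-1}_{\et}(Z',\Z/m)\to H^i_{\et}(S,\FFF)\to H^i_{\et}(Z,\Z/m) \]
the outer terms vanish for $i\geq 2$, by (1) and Lemma~\ref{Lem:quotient}.
\end{proof}

\subsection{Rigid functors}
Let $R$ be an $\Fp$-algebra. Call a functor $F$ from $R$-algebras to abelian groups \emph{rigid} if it commutes with filtered colimits and $F(A)\to F(A/I)$ is bijective for every henselian pair $(A,I)$.

\begin{Prop}
\label{Prop:transfer}
Let $F$ be rigid. If $x\in F(R)$ dies on every closed $R$-algebra, then it dies on an \'etale cover of $R$.
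\end{Prop}

\begin{proof}
Put $R_0\coloneqq R$, and let $R_{j+1}$ be the tensor product over $R_j$ of a set of representatives of all syntomic covers of $R_j$. Syntomic covers are stable under composition and base change, and they descend along filtered colimits. Hence $S\coloneqq\colim R_j$ is closed and is a filtered colimit of syntomic covers of $R$. So $x$ dies on a syntomic cover $A$ of $R$.

Write $A=R[t_1,\dots,t_n]/I$. By rigidity, $x$ dies on the henselization of $R[t_1,\dots,t_n]$ along $I$, and hence on an affine \'etale neighbourhood $W$ of $\Spec A$ in $\A^n_R$. Now $W$ is smooth over $R$ and has the quasi-section $\Spec A$. By Theorem~\ref{Thm:skolem} some \'etale cover of $\Spec R$ maps to $W$ over $R$, and $x$ dies on it.
\end{proof}

\begin{Cor}
\label{Cor:Pic}
Let $X$ be an affine $\Fp$-scheme.
\begin{enumerate}
\item Let $T\to X$ be finite, $L\in\Pic(T)$ and $m\geq 1$. Then there is an \'etale cover $X'\to X$ such that $L$ becomes an $m$-th power on $T\times_XX'$.
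\item If $X$ is connected, then $\Pic(\tX)$ is uniquely divisible.
\end{enumerate}
\end{Cor}

\begin{proof}
Projective modules lift uniquely up to isomorphism along henselian surjections, and a finite algebra over a henselian pair is again henselian. So the functors $A\mapsto\Pic(T_A)/m$ and $A\mapsto\Pic(A)$ are rigid. For (1), apply Proposition~\ref{Prop:transfer} to the first one, using Lemma~\ref{Lem:closed}(2). Taking $T=X'$ for each \'etale cover $X'$ gives the divisibility in (2). For torsion-freeness, apply the proposition to the second functor, using Lemma~\ref{Lem:closed}(1).
\end{proof}

\begin{Thm}
\label{Thm:cd}
Let $X$ be an affine $\Fp$-scheme, $\FFF$ a torsion sheaf on $X$ and $i\geq 2$. Then every class in $H^i_{\et}(X,\FFF)$ dies on an \'etale cover. In particular, the universal cover of a connected affine $\Fp$-scheme has \'etale cohomological dimension at most one.
\end{Thm}

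\begin{proof}
The functor $A\mapsto H^i_{\et}(A,\FFF)$ is rigid by Gabber's affine analogue of proper base change \cite{Gab}. It vanishes on closed algebras by Lemma~\ref{Lem:closed}(3), so Proposition~\ref{Prop:transfer} applies. For the last claim, note that a universal cover is affine and that all its \'etale covers have sections.
\end{proof}

\section{Algebraic cycles}
\label{Sec:cycles}

\subsection{Rost--Schmid complexes}
\label{subsec:RS}
The strictly $\A^1$-invariant Nisnevich sheaves on smooth $k$-schemes form an abelian category, on which the contraction $M\mapsto M_{-1}$ is exact \cite{Mor}. A \emph{homotopy module} is a sequence $M_*$ of such sheaves with isomorphisms $(M_{n+1})_{-1}\cong M_n$. Homotopy modules form the heart of $\SH(k)$, and their kernels and colimits are computed termwise. Rost's cycle modules give examples \cite{Deg}.

For a strictly $\A^1$-invariant sheaf $M$ and a smooth $k$-scheme $X$, the groups $H^*(X,M)$ are computed by the Rost--Schmid complex, with terms
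\[ C^i(X,M)=\bigoplus_{x\in X^{(i)}}M_{-i}(\kappa(x),\omega_{x/X}). \]
It is contravariant for smooth morphisms and is a complex of Zariski sheaves \cite[Ch.~5]{Mor}. For a homotopy module $M_*$ we use the following standard facts; see \cite[Ch.~3--5]{Mor}, \cite[\S\S 5--6]{Fel1} and \cite{Fel2}.\footnote{We suppress units of $\GW(k)$ which depend only on degrees and sign conventions. They do not affect whether a cocycle is a coboundary.}

\begin{enumerate}[label=(RS\arabic*)]
\item\label{RS1} On fields, $M_*$ is a graded module over Milnor--Witt K-theory $\K^{\MW}_*$, whose degree zero part is $\GW$. In $\K^{\MW}_1$ we have
\[ [u^{2m}f]=[f]+m\,(1+\langle -1\rangle)\langle f\rangle[u]. \]
\item\label{RS2} Let $\iota\colon\Gamma\to P$ be a smooth divisor in a smooth $k$-scheme. A generator $\theta$ of its conormal bundle determines an isomorphism of complexes $\iota_*^\theta\colon C^*(\Gamma,M_0)\to C^{*+1}_\Gamma(P,M_1)$ onto the cochains supported on $\Gamma$. For a unit $v$ we have $\iota_*^{v\theta}=\iota_*^\theta\circ\langle v\rangle$.
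\item\label{RS3} Suppose that $\Gamma$ is the zero scheme of a function $f$. Let $q\colon P\to X$ be smooth of relative dimension one with $q\iota$ \'etale. Then for every cocycle $z\in C^i(X,M_0)$ we have\footnote{The points at which $q^*z$ has nonzero components are generic in their fibres, so $f$ is invertible there. Away from $\Gamma$ the formula holds because multiplication by the symbol of a unit preserves cocycles. Near $\Gamma$ it is the pullback along the \'etale map $(q,f)$ of the same formula for the coordinate on $X\times\A^1$.}
\[ d([f]\cdot q^*z)=\iota_*^{df}(q\iota)^*z. \]
\item\label{RS4} Let $\pi\colon P\to X'$ be a smooth morphism of smooth $k$-schemes, with $\Omega_{P/X'}$ free on one generator $\theta$. If $T\subset P$ is closed and finite over $X'$, then transfers define a map of complexes $\pi_*\colon C^{*+1}_T(P,M_1)\to C^*(X',M_0)$, compatible with enlarging $T$. If $\iota$ is a section of $\pi$, then $\pi_*\iota_*^\theta=\mathrm{id}$.
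\end{enumerate}

\subsection{A global form of Quillen's argument}
In the proof of the Gersten conjecture one localizes for two reasons: to make a projection smooth, and to make a certain divisor principal. In characteristic $p$ a smooth projection exists globally. With torsion coefficients, it is nearly enough for the divisor class to be divisible.

\begin{Lem}
\label{Lem:quillen}
Let $X$ be affine and \'etale over $\A^d_k$, and let $M_*$ be a homotopy module killed by $m\geq 1$. Let $z\in C^i(X,M_0)$ be a cocycle with $i\geq 1$. Then there is an \'etale cover $X'\to X$ on which the pullback $z'$ of $z$ is cohomologous to a cocycle with components
\[ (1-\langle v_x\rangle)\,z'_x,\qquad v_x\in\kappa(x)^\times. \]
\end{Lem}

\begin{proof}
We may assume $z\neq 0$. An affine $k$-scheme which is \'etale over $\A^d_k$ also admits a \emph{finite} \'etale map to $\A^d_k$ \cite[\S 5]{Ach}, and we fix one. Let $Z\subset X$ be the closure of the support of $z$. Since $i\geq 1$, its image is a proper closed subset of $\A^d$. By Nagata's proof of Noether normalization, we can apply an automorphism of $\A^d$ so that $Z$ is finite over $B\coloneqq\A^{d-1}$ via the first $d-1$ coordinates. The map $X\to B$ is smooth, and $\Omega_{X/B}$ is free on the differential $dt$ of the last coordinate.

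The diagonal is a Cartier divisor in $X\times_BX$. Restrict its line bundle to $X\times_BZ$, which is finite over the first factor. By Corollary~\ref{Cor:Pic} there is an \'etale cover $X'\to X$ such that this line bundle becomes a $2m$-th power on $T\coloneqq X'\times_BZ$. Put $P\coloneqq X'\times_BX$, with projections
\[ X'\xleftarrow{\ \pi\ }P\xrightarrow{\ q\ }X. \]
Let $\iota\colon X'\to P$ be the graph of $X'\to X$, with image $\Gamma$. Then $T=q^{-1}(Z)$, and $\oO(\Gamma)|_T\cong N^{2m}$ for a line bundle $N$ on $T$.

Choose local generators of $N$ and lift their $2m$-th powers to local generators of $\oO(\Gamma)$. We obtain open subsets $U_\alpha\subset P$ which cover $T$, and equations $f_\alpha$ for $\Gamma$ on $U_\alpha$, such that the unit $f_\alpha/f_\beta$ restricts to a $2m$-th power on $T\cap U_\alpha\cap U_\beta$. The cocycle $q^*z$ is supported on $T$ and is killed by $m$. By \ref{RS1}, the cochains $[f_\alpha]\cdot q^*z$ therefore agree on overlaps. They glue to a cochain
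\[ y\in C^i_T(P,M_1). \]

The conormal bundle of $\Gamma$ is $\Omega_{P/X'}|_\Gamma$, so on $\Gamma\cap U_\alpha$ we can write $df_\alpha=v_\alpha\,dt$ with a unit $v_\alpha$. By \ref{RS2} and \ref{RS3} we have $dy=\iota_*^{dt}z''$, where $z''\in C^i(X',M_0)$ is supported over $Z$ and equals $\langle v_\alpha\rangle z'$ on $\iota^{-1}(U_\alpha)$. By \ref{RS4} it follows that
\[ z''=\pi_*dy=d\pi_*y. \]
So $z'$ is cohomologous to $z'-z''$, which has the required form.
\end{proof}

\begin{Thm}
\label{Thm:vanishing}
Let $X$ be a connected smooth affine $k$-scheme and let $M_*$ be a torsion homotopy module. Then $H^i(\tX,M_n)=0$ for all $i\geq 1$ and $n\in\Z$.
\end{Thm}

\begin{proof}
After shifting and passing to a filtered colimit, we may assume that $n=0$ and $mM_*=0$. It suffices to show that for every smooth affine $X$, each class $\xi\in H^i(X,M_0)$ dies on an \'etale cover. By Lemma~\ref{Lem:tubular}, $X$ is a retract of an affine scheme $U$ which is \'etale over some $\A^d$. An \'etale cover of $U$ which kills the pullback of $\xi$ restricts to an \'etale cover of $X$ which kills $\xi$. So we may assume $X=U$.

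Represent $\xi$ by a cocycle $z$ and apply Lemma~\ref{Lem:quillen} successively $d$ times. We obtain an \'etale cover $X'$ on which the pullback $z'$ is cohomologous to a cocycle with components
\[ (1-\langle v_{x,1}\rangle)\cdots(1-\langle v_{x,d}\rangle)\,z'_x. \]
Each field factor of $\kappa(x)\otimes_k\overline k$ has transcendence degree $d-i<d$ over $\overline k$. By the Tsen--Lang theorem, every $d$-fold bilinear Pfister form over such a field is isotropic, hence metabolic. So the products of the $1-\langle v_{x,j}\rangle$ vanish in its Grothendieck--Witt ring. Only finitely many points $x$ occur, so this already happens over a finite extension $k'$ of $k$. Then $\xi$ dies on the \'etale cover $X'\otimes_kk'$.
\end{proof}

\begin{Cor}
\label{Cor:cycles}
Let $X$ be a connected smooth affine $k$-scheme and let $j\geq 0$.
\begin{enumerate}
\item For $i\geq 1$ the group $\CH^i(\tX)$ is uniquely divisible, and the kernel of $\CH^i(X)\to\CH^i(\tX)$ is the torsion subgroup.
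\item If $m$ is prime to $p$, then $H^i(\tX,\Z/m(j))=0$ for $i\neq 0$, and the map $H^i(\tX,\Z/m(j))\to H^i_{\et}(\tX,\mu_m^{\otimes j})$ is an isomorphism for all $i$.
\item $H^i(\tX,\Z/p^a(j))=0$ for $i\neq j$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) We have $\CH^i=H^i(-,\K^{\mathrm M}_i)$. Apply Theorem~\ref{Thm:vanishing} to the kernel and the cokernel of $m\colon\K^{\mathrm M}_*\to\K^{\mathrm M}_*$. The two long exact sequences show that $m$ is bijective on $H^i(\tX,\K^{\mathrm M}_i)$ for $i\geq 2$. The case $i=1$ is Corollary~\ref{Cor:Pic}(2). Hence torsion classes die on $\tX$. Conversely, a class which dies on a cover is killed by its degree.

(2) By the norm residue theorem \cite{Voe}, $\Z/m(j)$ is the truncation in degrees $\leq j$ of the derived pushforward of $\mu_m^{\otimes j}$ from the \'etale site. The cohomology sheaves $\HHH^b$ of this pushforward come from torsion cycle modules, so they have no higher cohomology on $\tX$. Thus $H^b_{\et}(\tX,\mu_m^{\otimes j})=H^0(\tX,\HHH^b)$. Likewise, $H^b(\tX,\Z/m(j))$ equals this group for $b\leq j$ and is zero for $b>j$. The \'etale cohomology vanishes for $b\neq 0$ by Achinger's theorem, which gives both claims.

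(3) By Geisser--Levine \cite{GL} we have $\Z/p^a(j)\simeq(\K^{\mathrm M}_j/p^a)[-j]$, so this is a case of Theorem~\ref{Thm:vanishing}.
\end{proof}

\subsection{Sheaves without transfers}
Unstable homotopy sheaves need not come from homotopy modules. To treat them we use a theorem of Bachmann \cite{Bac}, conjectured in \cite[Conj.~6.10]{BY}. Let $\SH^{S^1}(i)$ be the localizing subcategory of motivic $S^1$-spectra over $k$ generated by the objects $\G_m^{\wedge i}\wedge U_+$ with $U$ smooth. Give it the $t$-structure whose connective part is generated by these objects, and define $\SH^{\mathrm{eff}}(i)\subset\SH(k)$ in the same way. The theorem says that for $i\geq 3$ the infinite $\G_m$-loop functor induces an equivalence
\[ \SH^{\mathrm{eff}}(i)^\heartsuit\xrightarrow{\ \sim\ }\SH^{S^1}(i)^\heartsuit. \]
In particular, for $A\in\SH^{S^1}(i)^\heartsuit$ there is a homotopy module $N_*$ with $\pi_0A\cong N_0$.

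\begin{Cor}
\label{Cor:unstable}
Let $X$ be a connected smooth affine $k$-scheme and let $M$ be a torsion strictly $\A^1$-invariant sheaf. Then $H^i(\tX,M)=0$ for $i\geq 3$.
\end{Cor}

\begin{proof}
We may assume $mM=0$. It suffices to show that each $\xi\in H^i(X,M)$ dies on an \'etale cover. The class $\xi$ is supported on a closed subset $Z$ of codimension $\geq i$. So it comes from a map of $S^1$-spectra
\[ \Theta\coloneqq\Sigma^{-i}\Sigma^\infty_{S^1}\bigl(X/(X\setminus Z)\bigr)\to M. \]
Stratify $Z$ by smooth subschemes with trivial normal bundles. By homotopy purity, $\Theta$ is an iterated extension of objects $\Sigma^{c-i}\G_m^{\wedge c}\wedge U_+$ with $c\geq i$. Hence it is a connective object of $\SH^{S^1}(i)$.

Connective objects of $\SH^{S^1}(i)$ are connective for the ordinary homotopy $t$-structure. Therefore $\Theta\to M$ factors through the truncation $A\in\SH^{S^1}(i)^\heartsuit$ of $\Theta$, then through $\pi_0A\cong N_0$, and finally through $N_0/m$. So $\xi$ lifts to $H^i(X,N_0/m)$, and Theorem~\ref{Thm:vanishing} applies to $N_*/m$.
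\end{proof}

\section{Vector bundles}
\label{Sec:bundles}

We work with pointed motivic spaces over $k$ and write $\pi_j$ for their homotopy sheaves. These are strictly $\A^1$-invariant for $j\geq 2$. The following results will be used.
\begin{enumerate}[label=(\alph*)]
\item\label{a} For smooth affine $X$, the set $[X,\BSL_r]$ of free homotopy classes is the set of isomorphism classes of $\SL_r$-torsors on $X$ \cite[Thm.~4.1.1]{AHW}.
\item\label{b} For $r\geq 2$ the space $\BSL_r$ is simply connected, and $\BSL_{r-1}\to\BSL_r$ has fibre $\A^r\setminus 0$. The latter is $(r-2)$-connected with $\pi_{r-1}=\K^{\MW}_r$ \cite{Mor}. The fundamental class
\[ u_r\colon\A^r\setminus 0\to K(\Z(r),2r-1) \]
induces the canonical surjection $\K^{\MW}_r\to\K^{\mathrm M}_r$ on $\pi_{r-1}$.
\item\label{c} Over a field which is not formally real, $u_r$ is a rational equivalence \cite[Thm.~5]{AFH}. Its source and target are simple spaces, so it induces isomorphisms on $\pi_j\otimes\Q$ for all $j\geq 1$ \cite[\S 4]{AFH}.
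\end{enumerate}
Let $\Phi_r$ be the fibre of the Chern class map
\[ c=(c_2,\dots,c_r)\colon\BSL_r\to K_r\coloneqq\prod_{i=2}^rK(\Z(i),2i). \]
The space $K_r$ is simply connected, so $\Phi_r$ is connected.

\begin{Lem}
\label{Lem:fibre}
The space $\Phi_r$ is simply connected. If $X$ is a connected smooth affine $k$-scheme, then
\[ H^j(\tX,\pi_j\Phi_r)=H^{j+1}(\tX,\pi_j\Phi_r)=0\qquad\text{for all }j\geq 2. \]
\end{Lem}

\begin{proof}
The space $\Phi_1$ is contractible, so let $r\geq 2$. The cofibre of $\BSL_{r-1}\to\BSL_r$ is the Thom space of the tautological bundle. Its Thom class provides a null-homotopy of $c_r$ on $\BSL_{r-1}$. This yields a map from the arrow $\BSL_{r-1}\to\BSL_r$ to the inclusion $K_{r-1}\to K_r$, and the induced map on fibres is $\pm u_r$. Writing $\Psi_r$ for the fibre of $u_r$, we get a fibre sequence
\[ \Psi_r\to\Phi_{r-1}\to\Phi_r. \]
By \ref{b} and \ref{c}, the space $\Psi_r$ is $(r-2)$-connected and has torsion homotopy sheaves. By induction, $\Phi_r$ is simply connected with torsion homotopy sheaves, and $\pi_2\Phi_2\to\pi_2\Phi_r$ is surjective.

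Corollary~\ref{Cor:unstable} now gives every claimed vanishing except that of $H^2(\tX,\pi_2\Phi_r)$. Applied to the kernel of $\pi_2\Phi_2\to\pi_2\Phi_r$, it also reduces this last case to $r=2$. There we have an exact sequence
\[ \HHH^1(\Z(2))\to\pi_2\Phi_2\to\ker(\K^{\MW}_2\to\K^{\mathrm M}_2)\to 0. \]
The contraction of $\HHH^1(\Z(2))$ is $\HHH^0(\Z(1))=0$. So its image in $\pi_2\Phi_2$ has zero contraction, and the Rost--Schmid complex shows that this image has no higher cohomology. The kernel of $\K^{\MW}_*\to\K^{\mathrm M}_*$ is a module over the finite Witt ring of $\Fp$, hence a torsion homotopy module. It has no higher cohomology on $\tX$ by Theorem~\ref{Thm:vanishing}.
\end{proof}

\begin{Thm}
\label{Thm:bundles}
Let $X$ be a connected smooth affine $k$-scheme and let $r\geq 1$. Then the Chern classes define a bijection
\[ (c_1,\dots,c_r)\colon\Vect_r(\tX)\xrightarrow{\ \sim\ }\prod_{i=1}^r\CH^i(\tX) \]
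on the set of isomorphism classes of vector bundles of rank $r$.
\end{Thm}

\begin{proof}
Consider the Moore--Postnikov tower $\BSL_r\to\dots\to E_2\to E_1=K_r$ of $c$, see \cite[\S 6.1]{AF}. Since the base and the fibre of $c$ are simply connected, $E_j$ is the fibre of a map $E_{j-1}\to K(\pi_j\Phi_r,j+1)$. The functor
\[ \Map(\tX,-)\coloneqq\colim_{X'}\Map(X',-) \]
preserves fibre sequences. By Lemma~\ref{Lem:fibre}, it sends $K(\pi_j\Phi_r,j+1)$ to a simply connected space. Hence $[\tX,E_j]\to[\tX,E_{j-1}]$ is bijective for $j\geq 2$. All $X'$ have Nisnevich cohomological dimension at most $\dim X$, so $[\tX,\BSL_r]=[\tX,E_j]$ for $j>\dim X$. By \ref{a}, the $\SL_r$-torsors on $\tX$ are thus in bijection with $\prod_{i=2}^r\CH^i(\tX)$. Chern classes depend only on the underlying vector bundle, so the same holds for rank $r$ bundles with trivial determinant.

By Corollary~\ref{Cor:Pic}(2), every bundle of rank $r$ on $\tX$ is of the form $E\otimes N$ with $\det E$ trivial and $N$ a line bundle, and $E,N$ are unique up to isomorphism. We have $c_1(E\otimes N)=r\,c_1(N)$. For $i\geq 2$, the difference $c_i(E\otimes N)-c_i(E)$ is a polynomial in $c_1(N)$ and $c_2(E),\dots,c_{i-1}(E)$. This triangular change of variables is a bijection of $\prod_{i=1}^r\CH^i(\tX)$, which proves the theorem.
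\end{proof}

\begin{Cor}
\label{Cor:modules}
Let $R$ be an $\Fp$-algebra, let $P,Q$ be projective $R$-modules of rank $r$, and let $0\leq s\leq r$.
\begin{enumerate}
\item There is an \'etale cover $R'$ of $R$ with $P_{R'}\cong Q_{R'}$ if and only if $[P]-[Q]$ is torsion in $\K_0(R)$.
\item There is an \'etale cover $R'$ of $R$ such that $P_{R'}$ has a free summand of rank $s$ if and only if $\gamma^i([P]-r)$ is torsion in $\K_0(R)$ for all $i>r-s$.
\end{enumerate}
\end{Cor}

\begin{proof}
For an \'etale cover $R'$, the kernel of $\K_0(R)\to\K_0(R')$ is killed by $[R']$, by the projection formula. This class has positive rank everywhere, so it is a unit in $\K_0(R)\otimes\Q$. Hence the kernel is torsion. Moreover, $\gamma^i([P']-r')=0$ for $i>r'$ whenever $P'$ has rank $r'$. This shows that both conditions are necessary, and that only finitely many $i$ matter in (2).

For the converse, write $R$ as a quotient of a polynomial algebra over $\Fp$, and let $A$ be the henselization of that algebra along the kernel. Then $P$ and $Q$ lift to $A$, and $\K_0(A)\cong\K_0(R)$ as $\lambda$-rings. Since $A$ is a filtered colimit of smooth $\Fp$-algebras, the modules and the finitely many torsion relations descend to one of them. So we may assume that $X=\Spec R$ is smooth over $\Fp$, and also that it is connected.

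In case (1), the Chern classes of $P$ and $Q$ agree in $\CH^*(X)\otimes\Q$. By Corollary~\ref{Cor:cycles}(1) they agree in $\CH^*(\tX)$, so $P$ and $Q$ are isomorphic on $\tX$ by Theorem~\ref{Thm:bundles}.

In case (2), the component of degree $i$ of the Chern character of $\gamma^i([P]-r)$ is $c_i(P)$. So for $i>r-s$ the class $c_i(P)$ is torsion, and it vanishes on $\tX$. By Theorem~\ref{Thm:bundles} there is a bundle $P'$ of rank $r-s$ on $\tX$ with the same Chern classes as $P$, where $P'=0$ if $s=r$. By the same theorem, $P\cong P'\oplus\oO^s$ on $\tX$.

In both cases the isomorphism is defined on an \'etale cover of $X$.
\end{proof}

\end{document}
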